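\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cat}{\textup{CAT(0)}}
\newcommand{\emf}[1]{\textbf{\textit{#1}}}

\begin{document}

\title[The isomorphism problem for CAT(0) groups]{On the unsolvability of the triviality and isomorphism problems for CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide, from a finite presentation of a \cat\ group, whether the group is trivial. In particular, \cat\ groups have unsolvable isomorphism problem. Their word problems admit no uniform solution, their second homology cannot be computed, and they do not form a recursively enumerable class. We deduce that there is a \cat\ group that acts geometrically on no piecewise Euclidean \cat\ complex.
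\end{abstract}
\maketitle

A \cat\ group is a group that acts geometrically (properly, cocompactly and by isometries) on a proper \cat\ space. Such a group is finitely presented, and its word and conjugacy problems are solvable \cite[III.$\Gamma$.1]{BH}. The third of Dehn's problems has remained open for this class. Isomorphism can be decided among hyperbolic groups, by work of Sela, Dahmani--Groves and Dahmani--Guirardel \cite{S,DGr,DGu}, while Bridson \cite{B1} showed that it cannot be decided among combable groups. Bridson and Reeves \cite{BR} single out the \cat\ groups as one of the classes for which the answer was unknown; see also \cite{B2}. In this article we settle the question.

We follow the conventions of \cite{BR}: an algorithm for a class of groups receives finite presentations, and must halt with the correct answer whenever the groups presented lie in the class.

\begin{thmA}
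There is no algorithm that decides whether a finite presentation of a torsion-free \cat\ group presents the trivial group. Hence the isomorphism problem for \cat\ groups is unsolvable, and there is no uniform solution to their word problems.
\end{thmA}

Triviality is decidable among automatic groups \cite{E+}, and hence among cocompactly cubulated groups. So Theorem A concerns \cat\ groups that are far from the familiar examples. It is a special case of the following analogue of the Adian--Rabin theorem \cite{Ad,Ra}. Turing machines are always started on a blank tape.

\begin{thmB}
There is an algorithm that, given a finite presentation of a group $Q$ and a Turing machine $M$, produces a finite presentation of a group $H_M$ with the following properties.
\begin{enumerate}
\item If $M$ halts, then $H_M\cong Q$.
\item If $M$ does not halt, then $H_M$ is the fundamental group of a compact non-positively curved space, and $H_2(H_M,\Z)\ne0$.
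\end{enumerate}
\end{thmB}

\begin{corollary}\label{c:re}
If a recursively enumerable set of finite presentations includes a presentation of every \cat\ group, then it includes a presentation of every finitely presented group. In particular, none of the following classes is recursively enumerable: \cat\ groups, combable groups, groups satisfying a quadratic isoperimetric inequality.
\end{corollary}

Bridson and Reeves construct the skeleta of a classifying space from an arbitrary presentation of an automatic group. Their construction also applies to combable groups, and so to \cat\ groups, if one supplies a fellow-traveller constant and a list of the short relations. Some such extra input is indispensable.

\begin{thmC}
No algorithm computes $H_2(\Gamma,\Z)$, or constructs a finite $3$-skeleton of a $K(\Gamma,1)$, from a finite presentation of a \cat\ group $\Gamma$.
\end{thmC}

Leary and Minasyan \cite{LM} found \cat\ groups that are not biautomatic. Their groups act on products of trees and Euclidean spaces. Theorem B implies that in general there is no polyhedral model at all.

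\begin{thmD}
There is an infinite torsion-free \cat\ group that has no non-trivial homomorphism to an automatic group, to a linear group, or to the fundamental group of a finite non-positively curved piecewise Euclidean complex. In particular, it has no geometric cellular action on a piecewise Euclidean \cat\ complex.
\end{thmD}

Here is the idea of the proof. We build a square complex that carries large flat right-angled triangles, and we stretch each of them horizontally by a factor that is read from the word on its hypotenuse. Longer words specify the factor more accurately. If $M$ does not halt, the factor is essentially constant along every hypotenuse. This lets us thicken the complex to a compact non-positively curved space in which the hypotenuses lie in a convex subspace. Triangles with a small factor have an angle $\pi/3$ at one end of the hypotenuse, and those with a large factor have an angle $\pi/3$ at the other end. We may therefore assemble 24 copies of the space in the pattern of the spherical $(2,3,3)$ tessellation without creating positive curvature. If $M$ halts, however, the factor can drift from the small value to the large one along a single enormous hypotenuse. The 24 copies of that triangle form a sphere, and the sphere kills a prescribed loop.

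The square complex comes from a set of Wang tiles in which any two adjacent sides determine the tile. Kari and Papasoglu \cite{KP} constructed aperiodic sets of this kind from Robinson's hierarchy \cite{Ro} and related them to non-positive curvature; Lukkarila \cite{Lu} and Le Gloannec--Ollinger \cite{LO} developed the method further. Our tiles belong to this tradition, but we prove everything that we need about them. The thickening is a metric relative of the collaring of tiles in \cite{AP}.

\section{A reduction of Theorem B}

We use the following facts from \cite{BH}, mostly without comment. A complete, simply connected length space that is non-positively curved (locally \cat) is \cat\ (II.4.1). A local isometry between complete connected non-positively curved spaces lifts to an isometric embedding of universal covers (II.4.14). Nearest-point projection to a complete convex subset of a \cat\ space is well defined and $1$-Lipschitz (II.2.4). A piecewise Euclidean $2$-complex is non-positively curved if every circuit in every vertex link has length at least $2\pi$ (II.5). Gluing two \cat\ spaces along isometric complete convex subsets gives a \cat\ space (II.11.1). Finally, if $A$ and $Z$ are compact and non-positively curved, then so is the space obtained by attaching a \emf{tube} $A\times[0,1]$ to $Z$ by local isometries at its ends (II.11.13).

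Sections \ref{s:counter} to \ref{s:sphere} are devoted to the following result.

\begin{thm}\label{t:word}
There is an algorithm that, given a Turing machine $M$, produces a finite presentation of a group $G$ and a word $w$ such that:
\begin{enumerate}
\item if $M$ halts, then $w=1$ in $G$;
\item if $M$ does not halt, then $w\ne1$ and $G$ is the fundamental group of a compact non-positively curved space.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem B, assuming Theorem \ref{t:word}]
Put $G_1=G*\Z^2*\langle t\rangle$ and $a=[w,t]$. Let $S$ be the generating set of $G_1$ consisting of $t$ and the elements $tx$, where $x$ runs over the generators of $G*\Z^2$. Let $N\ge6$ be a multiple of $3$. To obtain $H_M$ from $G_1$, adjoin the generators of $Q$, generators $t_i$ for $i\in\Z/N$, and the following relators:
\begin{enumerate}
\item[(a)] $t_{i+1}at_{i+1}^{-1}t_i^{-1}$ for each $i$;
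\item[(b)] for each $\gamma\in S$, the word $\gamma$ followed by eleven of the letters $t_i$;
\item[(c)] each relator of $Q$, with three of the letters $t_i$ inserted after each of its letters.
\end{enumerate}
In (b) and (c) we use only indices divisible by $3$, and we take $N$ large enough that no index need be used twice. If $w=1$, then (a) kills the $t_i$ and (b) kills $G_1$, so $H_M\cong Q$.

Now suppose that $w\ne1$ and $G=\pi_1Z$, with $Z$ compact and non-positively curved. Wedge $Z$ with a flat torus and a very long circle. Then $a$ is represented by a closed local geodesic through the wedge point. Attach one end of a thin flat cylinder along it, and let $o$ be the point of the free end that lies over the wedge point. Rescale so that the cylinder has circumference $1$. Since $a$ traverses the long circle twice, each $\gamma\in S$ is represented by a locally geodesic loop at $o$ of length $l_\gamma<1$. As $\gamma\notin\langle a\rangle$, this loop is non-constant and meets the free end only at its endpoints.

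Regard the free end as an edge $a$, and add a loop of length $1$ at $o$ for each new generator. Attach unit squares for (a) and regular Euclidean polygons for (c). For (b) use a U-shaped Euclidean polygon: the bottom of the notch has length $l_\gamma$, each arm is bounded by four unit segments (one inside, one on top, two outside), and the base consists of three unit segments bulging outwards. Its angles are $3\pi/2$ at the ends of the side $\gamma$, and at least $\pi/2$ elsewhere.

Away from $o$ we are locally gluing half-discs along geodesics, so the curvature remains non-positive. Near $o$ the space is a $2$-complex. Write $x^-$ and $x^+$ for the initial and terminal ends of an edge $x$. The cylinder contributes to the link an arc of length $\pi$ from $a^-$ to $a^+$. The squares contribute edges joining $t_i^+$ to $a^\pm$ and to $t_{i+1}^-$, and joining $t_i^-$ to $t_{i+1}^-$. The graph formed by these edges has no circuit with fewer than four edges. In it, the ends of the letters $t_i$ used in (b) and (c) are pairwise non-adjacent, and for two different such letters, $t_i^+$ and $t_j^-$ have no common neighbour. Each of these ends lies in exactly one corner of the remaining polygons. Hence a circuit that avoids the arc has at least four edges, each of length at least $\pi/2$. A circuit that uses a corner of angle $3\pi/2$ also uses a second corner. Any other circuit contains the whole arc and at least two corners. So all circuits have length at least $2\pi$.

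The resulting space is compact and non-positively curved, hence aspherical, and its fundamental group is $H_M$. The class of the torus survives in $H_2$, since we attached no cells of dimension greater than $2$.
\end{proof}

\section{A counter controlled by a Turing machine}\label{s:counter}

A \emf{rule} over an alphabet $\Sigma$ is an expression $pq\to p'q'$ with $p,q,p',q'\in\Sigma$. It may be applied to any two consecutive symbols $pq$ of a word.

\begin{lem}\label{l:counter}
Given $M$ and an integer $B\ge2$, one can construct a finite alphabet $\Sigma$, a set of rules, and distinct symbols $\sigma_0,\sigma_1\in\Sigma$ with the following properties.
\begin{enumerate}
\item If $M$ halts, then some word beginning with $\sigma_0$ can be rewritten to a word beginning with $\sigma_1$.
\item If $M$ does not halt, then there is a function $\rho$ from the non-empty words to $[0,1+2/B]$ that is invariant under the rules, has $\rho(\sigma_0)=0$ and $\rho(\sigma_1)=1-1/B$, and satisfies $|\rho(T)-\rho(T')|\le3B^{-m}$ whenever $T$ and $T'$ have a common prefix of length $m\ge1$.
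\end{enumerate}
\end{lem}

\begin{proof}
A symbol consists of a digit in $\{0,\dots,B-1\}$, a work symbol, a permanent bit saying whether the symbol is \emph{marked}, and a tag. The tag is $L$, $R$, or a state of the following deterministic controller; a symbol tagged with a state is a \emph{head}.
\begin{itemize}
\item \emph{Return.} Move right until on a marked symbol.
\item \emph{Run.} Simulate $M$ on the work symbols, on a tape that starts here and extends to the left. Keep a flag on the leftmost position visited, and erase each work symbol on first visiting it, so that the previous contents are irrelevant.
\item \emph{Report.} If $M$ halts, go back to the marked symbol and enter the state \emph{carry}.
\item \emph{Carry.} If the digit is less than $B-1$, increase it by $1$ and go to \emph{return}. Otherwise replace it by $0$ and move left, staying in the state \emph{carry}.
\end{itemize}
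The rules are the steps of the controller. Writing $H$ for any state, a move to the right has the form $HR\to LH$ on tags, and a move to the left has the form $LH\to HR$. Both are permitted only if the first of the two symbols is unmarked. In a stationary step the neighbouring symbol is arbitrary and is unchanged. Let $\sigma_0$ and $\sigma_1$ be the unmarked symbols with tag $L$, blank work symbol, and digits $0$ and $B-1$ respectively.

If $M$ halts, take a long string of symbols $\sigma_0$ followed by a marked head in the state \emph{return}. The controller repeatedly adds $1$ to the number on the tape, and eventually the first symbol is $\sigma_1$.

Suppose that $M$ does not halt. Say that there is a \emph{break} between two consecutive symbols if the first is marked, or if their tags are not $LL$, $LH$, $HR$ or $RR$. The rules neither create nor destroy breaks. The \emph{first block} of a word is its longest prefix with no break. It contains at most one head, and a rule either leaves it unchanged or performs the next step of the controller in it. If the block has digits $d_1,\dots,d_n$, define its value to be $\sum d_iB^{-i}$, plus $B^{-h}$ if position $h$ holds a head in the state \emph{carry}.

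The value changes only at the last step of \emph{report}, when it increases by $B^{-n}$. Between two such steps there would be a complete halting computation of $M$, so there is at most one. Let $\rho(T)$ be the eventual value of the first block of $T$ when the controller runs in it for as long as it can. This is invariant under the rules, and exceeds the present value by at most $B^{-n}$.

If a common prefix of length $m$ contains a break, then $\rho(T)=\rho(T')$. If it does not, both first blocks have length at least $m$, and each of $\rho(T)$ and $\rho(T')$ exceeds the value of the prefix by an amount in $[0,3B^{-m}]$.
\end{proof}

\section{A square complex that runs the counter}\label{s:tiles}

\subsection{Arithmetic tiles}
Write a positive integer as $i=2^km$ with $m$ odd. We call $k$ the \emf{level} of $i$, and $(i\bmod2,\ k\bmod2,\ m\bmod24)$ its \emf{type}. The type determines $i\bmod6$ and $2^k\bmod3$. For $x\in\Z+\frac12$, let $n_i(x)$ be the multiple of $2^{k+1}$ nearest to $x$. The \emf{state} of $i$ at $x$ is the triple $(c,b,d)$, where
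\[
c=n_i(x)\bmod3,\qquad b=n_i(x)/2^{k+1}\bmod2,
\]
and $d$ is the minimum of $2$ and the number of integers of level $k+1$ between $i$ and $x$. The states of $i$ at $i\pm\frac12$ are
\begin{equation}\label{e:init}
\bigl(i\pm2^k,\ (m\pm1)/2,\ 0\bigr),
\end{equation}
and these depend only on the type.

For $1\le i<j$, the cell $(i,j)$ is the square $[j-1,j]\times[i-1,i]$, where \emf{row} $i$ crosses \emf{column} $j$. Colour its left and right sides by the type of $i$ together with the state of $i$ at $j-\frac12$ and $j+\frac12$ respectively. Colour its bottom and top by the type of $j$ together with the state of $j$ at $i-\frac12$ and $i+\frac12$. The coloured squares that arise form a fixed finite set, the \emf{arithmetic tiles}. We say that the row is \emf{active} if its entry $c$ differs from $j\bmod3$, and that the column is active if its entry $c$ differs from $i\bmod3$.

\begin{lem}\label{l:arith}
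Consider the tile at $(i,j)$, where $i$ has level $k$ and $j$ has level $l$.
\begin{enumerate}
\item Whether the row or column is active does not depend on which of its two sides is inspected. Both are active if and only if $k=l$. In that case, across the tile, both entries $b$ change, and the entries $c$ of the row and column become $2j-c$ and $2i-c$. Otherwise the entries $c,b$ do not change.
\item We have $l=k+1$ if and only if the column is active and the row is inactive with $b=1$; symmetrically for $k=l+1$. The row and column are never both inactive with $b=1$.
\item Any two adjacent sides determine the tile.
\item The right and bottom sides cannot have the same type and carry the two states \eqref{e:init} of that type.
\end{enumerate}
\end{lem}

\begin{proof}
The function $n_i$ jumps exactly at the integers of level $k$. If $k=l$, then $n_i(j\pm\frac12)=j\pm2^k$ and $n_j(i\pm\frac12)=i\pm2^k$. If $k<l$, then $n_i(j\pm\frac12)=j$, so the row is inactive, and it has $b=1$ exactly when $l=k+1$. In this last case $n_j(i\pm\frac12)$ is at distance $2^k$ from $i$, so the column is active. Together with the symmetric statements, this gives (1) and (2).

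For (3) it remains to recover the entries $d$. These change only if $|k-l|=1$, a case that we can recognise by (2). Suppose $l=k+1$; the other case is symmetric. The entry of the column is unchanged, and that of the row passes from $d$ on the left to $\min(2,d+1)$ on the right. If it is $2$ on the right, then it is $1$ on the left exactly when $j-i<8\cdot2^k$. Write $j-i=(\delta+8q)2^k$ with $0<\delta<8$. The number of integers of level $k+2$ between $i$ and $j$ is $e+q$, where $e\in\{0,1\}$ is determined by the two types. So $q=0$ if and only if the entry $d$ of the column equals $e$.

In (4) the row and column would both be active, so $k=l$. As the types agree, $j-i\ge24\cdot2^k$, which is incompatible with $d=0$.
\end{proof}

\subsection{The complex $X$}
Take $\Sigma$ and the rules from Lemma \ref{l:counter}, and add all trivial rules $pq\to pq$. We define a finite directed graph with vertex set $\Sigma\times\Z/6$. An edge, called a \emf{letter}, consists of a type, a rule $pq\to p'q'$, and symbols $\sigma,\sigma'$. It runs from $(\sigma,i-1)$ to $(\sigma',i)$, where $i$ is the residue mod $6$ given by the type. We require $(\sigma,\sigma')=(p,p')$ if $i$ is odd, and $\sigma=\sigma'$ if $i$ is even. The vertices $\lambda_0=(\sigma_0,0)$ and $\lambda_1=(\sigma_1,0)$ lie in one component, since carries arriving from the right can raise a digit from $0$ to $B-1$. We call this component $\Lambda$ and discard the others.

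A \emf{tile} is an arithmetic tile with the following decoration. The row and the column are each given a letter of the appropriate type, which is added to the colours of their two sides. The left and right sides also carry \emf{memory} symbols $\mu,\mu'\in\Sigma$. If $pq\to p'q'$ is the rule in the letter of the column, we require
\begin{equation}\label{e:memory}
(\mu,\mu')=(q,q')\ \text{ if } l=k,\qquad(\mu,\mu')=(p,p')\ \text{ if }l=k+1,
\end{equation}
and $\mu=\mu'$ otherwise. These cases are read from the tile by Lemma \ref{l:arith}. Two adjacent sides still determine a tile.

Let $X$ be the square complex with one vertex, a horizontal edge for each pair (letter, state), a vertical edge for each triple (letter, state, memory), and a square for each tile. Edges are directed to the right and upwards. The link is bipartite and has no double edges, so $X$ is non-positively curved. Each horizontal edge is \emph{labelled} by its letter.

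For a letter $a$ with rule $pq\to p'q'$, let $h(a)$ be the horizontal edge with letter $a$ and state \eqref{e:init} for the sign $-$. Let $v(a)$ be the vertical edge with letter $a$, state \eqref{e:init} for the sign $+$, and memory $q'$. A directed path $u=a_1\cdots a_n$ in $\Lambda$ defines a \emf{staircase} from $(0,0)$ to $(n,n)$ in the plane, with edges coloured $h(a_1),v(a_1),\dots,h(a_n),v(a_n)$. We call $u$ \emf{legal} if this colouring extends to a tiling of the cells $(i,j)$ with $1\le i<j\le n$. The tiling is then unique, and we write $\Delta_u$ for its union with the staircase. Subpaths of legal paths are legal, as are all paths of length $0$ or $1$.

\begin{prop}\label{p:speed}
Let $\e>0$, and take $B\ge\max(64,2^{41}/\e)$.
\begin{enumerate}
\item If $M$ halts, there is a legal path from $\lambda_0$ to $\lambda_1$.
\item If $M$ does not halt, there is a function $r$ from the legal paths to $[1,4.7]$ such that $r(\lambda_0)=1$, $r(\lambda_1)\ge4.4$, and
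\[
|r(u)-r(u')|\le\e|u|^{-6}
\]
whenever $u'$ is obtained by deleting the first or last letter of $u$.
\end{enumerate}
\end{prop}

To prove (2) we need to know that legal paths follow the arithmetic pattern. A \emf{numbering} of a path assigns consecutive positive integers to its letters, in agreement with their residues mod $6$. The level of a letter then means the level of its number. A letter is \emf{correct} if its type gives the true level mod $2$, and the true odd part mod $4$, of its number. Let $u_k$ denote $u$ with $2^k$ letters removed from each end.

\begin{lem}\label{l:correct}
Let $u$ be legal.
\begin{enumerate}
\item If, in some numbering, all letters of level at most $k$ are correct, then the rows and columns of these letters carry the entries $c,b$ prescribed by the numbering.
\item If $|u|\ge2^{k+4}$, there is a numbering in which all letters of $u_k$ of level at most $k$ are correct.
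\end{enumerate}
\end{lem}

\begin{proof}
For (1), the entries are right on the staircase by \eqref{e:init}, and we move away from it one cell at a time. Where two of the lines in question cross, Lemma \ref{l:arith}(1) dictates the right continuation. Where one of them crosses a line of higher level it is inactive, so its entries are unchanged, as they should be.

We prove (2) by induction on $k$. Suppose that the letters of $u_{k-1}$ of level less than $k$ are correct (an empty assumption if $k=0$). By (1), their rows and columns are inactive where they cross those of higher level, and so do not alter the entries $c,b$ of the latter.

Let $j$ be a letter of level $k$ in $u_k$. We claim that its type gives the true level mod $2$. This is clear if $k=0$. If $k>0$ and the claim fails, then row $j$ starts with $c=j+2^{k-1}$ and column $j$ starts with $c=j-2^{k-1}$, and one of them has $b=1$. They are therefore inactive when they reach column $j+2^{k-1}$ and row $j-2^{k-1}$ respectively. These two lines belong to $u_{k-1}$, and at these crossings they are inactive with $b=1$. This contradicts Lemma \ref{l:arith}(2).

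Adding $3\cdot2^{k+1}$ to the numbering does not affect the correctness of lower levels, and changes the odd parts at level $k$ by $2$ mod $4$. So we may assume that the first letter of level $k$ in $u_k$ is correct. Let $j$ and $j'=j+2^{k+1}$ be successive letters of level $k$ in $u_k$, whose types give odd parts $m$ and $m'$. Row $j$ and column $j'$ both start with $c=j+2^k$. They are inactive where they cross the lines numbered $j+2^k$, so they reach the cell $(j,j')$ with $c,b$ unchanged, and there both are active. In a tile where both lines are active, the entry $b$ on the left is $(m'-1)/2$. Here it is $(m+1)/2$. Thus $m'\equiv m+2\pmod4$, and $j'$ is correct if $j$ is.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:speed}]
(1) Take a derivation as in Lemma \ref{l:counter}(1), pad its words on the right to infinite words, and number their positions $0,1,2,\dots$. Schedule its steps at increasing positive integer times, so that a step at positions $k,k+1$ occurs at a time of level $k$. At every other time of level $k$, apply the trivial rule at these positions. Stop at a multiple of $6$. Let $a_i$ record the type of $i$, the rule applied at time $i$, and the first symbol before and after. This path is legal: use the arithmetic tiling, and let a row of level $k$ remember the current symbol in position $k+1$.

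(2) Let $u$ be legal of length $n$. If $n<32$, put $k=0$. Otherwise let $k$ be maximal with $2^{k+4}\le n$, and choose a numbering as in Lemma \ref{l:correct}(2). For each $m<k$, consider the row of the first letter of level $m$ in $u_k$. By Lemma \ref{l:correct}(1), within $u_k$ its memory obeys \eqref{e:memory} at the columns of levels $m$ and $m+1$, and is unchanged at the other columns of level at most $k$. It is also unchanged at columns of higher level, where the row is inactive with $b=0$.

Thus at each vertex of $u_{k+1}$ we have a word $T_0T_1\cdots T_k$, where $T_0$ is the symbol of the vertex and $T_{m+1}$ is the memory of the chosen row of level $m$. (If $k=0$ this word is defined at every vertex.) A letter of level $m<k$ applies its rule to $T_mT_{m+1}$. A letter of level at least $k$ changes at most $T_k$. Let $T(u)$ be the word at the middle vertex $\lfloor n/2\rfloor$, and put
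\[
r(u)=1+\tfrac72\rho(T(u)).
\]

Now compare $u$ with $u'$, whose parameter $k'$ is $k$ or $k-1$. If $k'>0$, the two numberings agree mod $2^{k'+1}$. Indeed they agree mod $2$, and if they agree mod $2^{m+1}$ with $m<k'$, then a letter of level $m$ near the middle is correct for both and gives agreement mod $2^{m+2}$. Moreover $T_{m+1}$ can be read from the rule in the next letter of level $m$ or $m+1$. Hence $T(u')$ is the prefix of length $k'+1$ of the word that $u$ defines at its middle vertex or at an adjacent one.

If $k\ge1$, Lemma \ref{l:counter}(2) now gives $|\rho(T(u))-\rho(T(u'))|\le6B^{-k}$. If $k=0$ the bound is $6/B$, because $\rho(pq)=\rho(p'q')$ for every rule. So, with $j=\max(k,1)$, we have $n<2^{j+5}$ and
\[
n^6|r(u)-r(u')|\le21\cdot2^{30}(64/B)^j\le2^{41}/B.\qedhere
\]
\end{proof}

\subsection{Collars}
Give the horizontal edges of $X$ length $1$ and the vertical edges length $4/\sqrt3$. The vertical coordinate $y$ will always be measured in units of $4/\sqrt3$. Let $\alpha$ be a vertical edge with coordinate $y\in[-7,0]$, and let $\beta$ be a horizontal edge of length $28$. Form $X^+$ from $X$ by attaching a rectangle $e\times\alpha$ below each horizontal edge $e$, a rectangle $\beta\times e$ to the right of each vertical edge $e$, and one rectangle $\beta\times\alpha$ in the corner. Thus the horizontal and vertical subgraphs of $X$ acquire product collars, and there is one edge $\alpha$ and one edge $\beta$ at the vertex of $X$. All edges parallel to $\beta$ are labelled $\beta$. The links are still simple bipartite graphs, so $X^+$ is non-positively curved.

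\section{Thickening the square complex}\label{s:thick}

In this section and the next we assume that $M$ does not halt. The number $\e$ will be chosen below, independently of $M$; this fixes $B$ once and for all.

\subsection{A surface for each legal path}
On the strip $\{(x,s):0<s\le1\}$ define
\[
\xi=x+1-(2-s)^2,\qquad\eta=x-1+\frac1s,\qquad f=x-\frac{1-s^3}{100}.
\]
Then $x-3\le\xi\le f\le x\le\eta$. For a legal path $u$ of length $n$, let
\[
A(u)=\{(x,s):\ \xi\ge0,\ \eta\le n\}.
\]
This is a point if $n=0$, and otherwise a compact curvilinear triangle with base $[0,n]\times\{1\}$. If $u'$ is the subpath between vertices $i$ and $j$, we identify $A(u')$ with $\{\xi\ge i,\ \eta\le j\}$ by translation. One should think of $(x,s)$ as a point at position $x$ that can see the subpath from $\lfloor\xi\rfloor$ to $\lceil\eta\rceil$.

Fix a smooth function $\chi\ge0$, with compact support in $(-1,1)$, whose integer translates sum to $1$. Let $r_{ij}=r_{ji}$ be the value of $r$ on the subpath between vertices $i$ and $j$. Give $A(u)$ the Riemannian metric $ds^2+g^2dx^2$, where
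\[
g=\ell+10^{-4}s^4,\qquad\ell=\sum_{i,j}\chi(x-i)\chi(\eta-j)\,r_{ij}.
\]
At each point this involves only the subpath that the point can see. So the metric on $A(u)$ restricts to that on $A(u')$.

For the indices that contribute at $(x,s)$ we have $1+|i-j|\ge1/(3s)$, so the corresponding numbers $r_{ij}$ differ from one another by $O(\e s^6)$. Hence the first and second derivatives of $\ell$ with respect to the variables $(x,\eta)$ are $O(\e s^6)$, with absolute constants. In the variables $(x,s)$ this gives $\ell_x=O(\e s^6)$, $\ell_s=O(\e s^4)$ and $\ell_{ss}=O(\e s^2)$. We fix $\e$ so small that
\begin{equation}\label{e:g}
1\le g\le5,\quad 3s^3\le10^4g_s\le5s^3,\quad g_{ss}>0,\quad|g_x|\le10^{-6}s^5.
\end{equation}

\begin{lem}\label{l:surface}
The space $A(u)$ is \cat. Its subsets $\{\xi\ge c\}$ and $\{\eta\le c\}$ are convex for all real $c$, and $f$ is a convex function on it. Moreover
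\[
\langle\nabla\xi,\nabla\eta\rangle<0,\qquad\langle\nabla f,\nabla\eta\rangle>0,\qquad\langle\nabla f,\nabla s\rangle>0.
\]
\end{lem}

\begin{proof}
The curvature is $-g_{ss}/g<0$. The Hessian of $s$ is $gg_s\,dx^2$, and the Hessian of a function $\pm x+\psi(s)$ has matrix
\[
\begin{pmatrix}\mp g_x/g+gg_s\psi'&\mp g_s/g\\ \mp g_s/g&\psi''\end{pmatrix}.
\]
On the vector $(\mp\psi',1)$, which is tangent to the level curve, its value is
\[
\psi''+gg_s\psi'^3+2\psi'g_s/g\mp\psi'^2g_x/g.
\]
For $\eta$ we have $\psi'=-s^{-2}$ and $\psi''=2s^{-3}$, and by \eqref{e:g} the other terms total less than $s^{-3}/100$ in absolute value. For $-\xi$ we have $|\psi'|\le4$ and $\psi''=2$, and the other terms total less than $1/5$. So the sublevel sets of $s$, $\eta$ and $-\xi$ are locally convex. It follows that the disc $A(u)$ is \cat, that its geodesics are Riemannian geodesics, and that the stated subsets, being connected, are convex.

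For $f$ we have $\psi'=0.03s^2$. The diagonal entries of the Hessian are at least $8\cdot10^{-6}s^5$ and $0.06s$, and the square of the off-diagonal entry is at most $2.5\cdot10^{-7}s^6$. So the Hessian is positive definite. Finally, the three inner products are $g^{-2}-2(2-s)s^{-2}$, $\ g^{-2}-0.03$ and $0.03s^2$.
\end{proof}

\begin{lem}\label{l:project}
Let $u^-$ denote $u$ with its last letter deleted, and let $\pi:A(u)\to A(u^-)$ be the nearest-point projection. Then $f\circ\pi\le f$. For each terminal subpath $u'$ of positive length, $\pi$ restricts to the projection $A(u')\to A(u'^-)$. The analogue of the second statement holds for deletion of the first letter.
\end{lem}

\begin{proof}
Let $n=|u|$. If $n=1$, the image is the point where $f$ takes its minimum value $0$. Suppose that $n\ge2$ and $z\notin A(u^-)$. Then $z'=\pi(z)$ lies on the curve $\eta=n-1$, and the initial vector $V$ of the geodesic from $z'$ to $z$ is a non-negative combination of the outward normals of $A(u^-)$ at $z'$.

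Unless $z'$ is the corner $(n-1,1)$, these normals are among $\nabla\eta$ and $-\nabla\xi$, so $d\xi(V)<0$. Since $\{\xi\ge\xi(z')\}$ is convex, we then have $\xi(z')>\xi(z)$. Thus, in all cases, $\pi$ preserves $\{\xi\ge i\}$ for $i\le n-1$, which gives the second statement. It also shows that $\xi(z')>0$. So $V$ is a non-negative combination of $\nabla\eta$ and $\nabla s$, whence $df(V)\ge0$, and $f(z)\ge f(z')$ by convexity. For the first letter, exchange the roles of $\eta$ and $-\xi$.
\end{proof}

\subsection{The space $Y$}
Let $\tilde X$ be the universal cover of $X^+$. We use the elementary theory of hyperplanes and convex subcomplexes in \cat\ cube complexes; see \cite{HW}. A \emf{rectangle} in $\tilde X$ is a subcomplex $I\times J$, where $I$ is a directed horizontal path and $J$ is a directed vertical path, either of which may be a point. Rectangles are convex, and a non-empty intersection of rectangles is a rectangle.

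Call $I\times J$ \emf{admissible} if $I$ is a point, a single edge labelled $\beta$, or a path whose label $u$ is legal. Put $A(I)=I$ in the first two cases and $A(I)=A(u)$ in the third. The \emf{sheet} of an admissible rectangle is the \cat\ space $A(I)\times J$. It contains the sheets of all subrectangles as convex subsets, and each of its points lies in a smallest such sheet.

For a subcomplex $D\subset\tilde X$, let $Y(D)$ be the union of the sheets of the admissible rectangles in $D$, identified along these inclusions. If $D$ is convex we give $Y(D)$ the quotient pseudometric, defined by finite chains of segments in sheets. Put $Y=Y(\tilde X)$.

\begin{prop}\label{p:Y}
The space $Y$ is \cat, and $Y(D)\to Y$ is an isometric embedding for every convex subcomplex $D$.
\end{prop}

\begin{proof}
Every convex subcomplex is a directed union of finite ones. So it suffices to show, for finite convex $D'\subset D$, that $Y(D')\to Y(D)$ preserves distances and that $Y(D)$ is \cat.

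For the first claim we construct a $1$-Lipschitz retraction. By induction we may assume that $D'$ is the complement of a minimal half-space of $D$, bounded by a hyperplane $\mathfrak h$. Every vertex of this half-space is adjacent to $\mathfrak h$. Hence each admissible rectangle of $D$ that is not in $D'$ lies in an admissible rectangle whose first or last row or column is dual to $\mathfrak h$. On the sheet of such a rectangle, use the nearest-point projection that deletes this row or column. By Lemma \ref{l:project} these maps agree on overlaps, and together with the identity of $Y(D')$ they give the retraction.

We prove the second claim by induction on the size of $D$. If $D$ is an admissible rectangle, then $Y(D)$ is its sheet. Otherwise we shall find proper convex subcomplexes $D_1,D_2$ that intersect, such that every admissible rectangle lies in one of them. Then $Y(D)$ is obtained by gluing the \cat\ spaces $Y(D_1)$ and $Y(D_2)$ along the compact convex subspace $Y(D_1\cap D_2)$, and so is \cat.

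If $D$ is an inadmissible rectangle, we obtain $D_1$ and $D_2$ by deleting its first and its last column. If $D$ is not a rectangle, then at some vertex it has two edges $e_1,e_2$ of one of the following kinds:
\begin{itemize}
\item one is horizontal, one is vertical, and they span no square;
\item both are horizontal or both are vertical, and both point towards the vertex or both away from it.
\end{itemize}
(Without pairs of the first kind $D$ is a product of two trees, and without pairs of the second kind these trees are directed paths.) Let $D_i$ be the half-space that contains the vertex and is bounded by the hyperplane dual to $e_i$. The two hyperplanes are disjoint, and a rectangle lying in neither $D_i$ would be crossed by both. This is impossible: in a rectangle, hyperplanes dual to horizontal edges cross those dual to vertical edges, and parallel hyperplanes are coherently directed.
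\end{proof}

The group $\pi_1X^+$ acts by isometries on $Y$ and on its completion $\overline Y$, which is \cat. The points with $s=1$, together with the sheets over $\beta$, form a copy of $\tilde X$. Since $g\ge1$, forgetting $s$ defines an equivariant $1$-Lipschitz map $\overline Y\to\tilde X$. So the displacements of non-trivial elements are bounded away from zero. Each point of $Y$ is within $\delta$ of a point with $s\ge\delta$, and such points lie in finitely many orbits of sheets. Thus
\[
\mathcal Y=\overline Y/\pi_1X^+
\]
is complete and totally bounded. It is a compact non-positively curved space, and $X^+\hookrightarrow\mathcal Y$ induces an isomorphism of fundamental groups.

\section{A convex hypotenuse}\label{s:wall}

\subsection{The cubical hull of the staircases}
Let $\tilde\Lambda$ be the universal cover of $\Lambda$. An \emf{extended path} $\omega$ is a legal path $u$ in $\tilde\Lambda$, optionally preceded by $\alpha$ if $u$ starts over $\lambda_0$, and optionally followed by $\beta$ if $u$ ends over $\lambda_1$. Let $\Delta_\omega$ be $\Delta_u$ together with a collar along the bottom if $\alpha$ is present, a collar along the right side if $\beta$ is present, and the corner rectangle if both are. The vertices of $\Delta_\omega$ correspond to the extended subpaths of $\omega$: the vertex $(x,y)$ is the subpath from $y$ to $x$, and the lower right vertex is $\omega$ itself.

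Let $\Delta$ be the union of the $\Delta_\omega$, identified along the inclusions given by subpaths. It collapses onto the union of the staircases, which is a subdivision of the tree $\tilde\Lambda$. So $\Delta$ is simply connected. The colouring defines a map $\Delta\to X^+$ that is invariant under $\pi_1\Lambda$.

\begin{lem}
The map $\Delta\to X^+$ is a local isometry.
\end{lem}

\begin{proof}
At a vertex $\omega$, the horizontal edges shorten or lengthen the path at its end, and the vertical edges do so at its start. Their directions and letters distinguish their images in the link. We must check that a horizontal and a vertical edge span a square whenever their images do.

If one edge shortens and the other lengthens, they span a square. If both shorten, they span a square unless $\omega$ is a single letter $a$, and then their images span none by Lemma \ref{l:arith}(4). If both lengthen and one of them adds $\alpha$ or $\beta$, they span a square of a collar. Finally, suppose that they lengthen $u$ to $a'u$ and $ua$. A square spanned by their images is a tile that completes the tiling for $a'ua$. So this path is legal, and the square lies in $\Delta$.
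\end{proof}

We may therefore regard $\Delta$ as a convex subcomplex of $\tilde X$, and $\pi_1\Lambda$ as a subgroup of $\pi_1X^+$. By Proposition \ref{p:Y}, $Y(\Delta)$ is convex in $Y$. It is not cocompact under $\pi_1\Lambda$, and the purpose of the thickening is to let us cut it down.

\subsection{Truncating the hull}
Let $\omega$ be an extended path whose underlying legal path $u$ has length $n$. If $\beta$ is absent, put $A_\omega=A(u)$. If $\beta$ is present, let $A_\omega$ be $A(u)$ with a segment of length $28$ attached at $(n,1)$, and extend $f$ along the segment with slope $\frac14$. At the point of attachment $g\ge r(\lambda_1)\ge4.4$, so $|\nabla f|^2=g^{-2}+0.03^2<\frac1{16}$ there. Hence $f$ is convex on $A_\omega$. Let $J_\omega$ be $[-7,n]$ or $[0,n]$ according as $\alpha$ is present or not. On the \cat\ space $E_\omega=A_\omega\times J_\omega$ we have the convex function
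\[
F(z,y)=f(z)-y.
\]

The set $Y(\Delta_\omega)$ is a subset of $E_\omega$. It contains all points over the segment $\beta$, and it contains $(z,y)$ with $z\in A(u)$ exactly when $y\le\lfloor\xi(z)\rfloor$. Since $\xi\ge f-3$, we have
\begin{equation}\label{e:inside}
\{F\ge6\}\subset Y(\Delta_\omega).
\end{equation}
The functions $F$ for different $\omega$ agree, and define a $\pi_1\Lambda$-invariant function on $Y(\Delta)$. Let $W\subset Y(\Delta)$ be the set where $F\le6$.

\begin{prop}\label{p:wall}
The set $W$ is convex in $Y$, and $\pi_1\Lambda$ acts cocompactly on its closure $\overline W\subset\overline Y$.
\end{prop}

\begin{proof}
Let $R_\omega$ be the nearest-point projection of $E_\omega$ to its convex subset $\{F\le6\}$. Points that it moves land on $\{F=6\}$, so by \eqref{e:inside} it maps $Y(\Delta_\omega)$ into itself.

We claim that these maps are compatible. Let $\omega$ be a subpath of $\omega'$, let $P\in Y(\Delta_\omega)$ have $F(P)>6$, and put $P'=R_{\omega'}(P)$. Consider the following self-map of $E_{\omega'}$. In the first factor, apply the projections that delete, one at a time, the edges of $\omega'$ beyond the end of $\omega$. In the second factor, replace $y$ by the maximum of $y$ and the initial point of $J_\omega$. This map is $1$-Lipschitz, fixes $P$, and by Lemma \ref{l:project} does not increase $F$. By uniqueness of nearest points it fixes $P'$. So the rectangle of the smallest sheet containing $P'$ extends neither to the right of $\Delta_\omega$ nor below it. As this rectangle lies in $\Delta_{\omega'}$, it lies in $\Delta_\omega$. Since $E_\omega$ is convex in $E_{\omega'}$, we conclude that $P'=R_\omega(P)$.

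Each point of $Y(\Delta)$ lies in a smallest $Y(\Delta_\omega)$, so we obtain a retraction $R:Y(\Delta)\to W$. Each sheet lies in some $Y(\Delta_\omega)$, and $R$ takes a segment in that sheet to a path in $Y(\Delta_\omega)$ that is no longer, as measured in $E_\omega$. Since $Y(\Delta_\omega)$ is a finite union of sheets, each closed and convex in $E_\omega$, this length bounds the distance in $Y$ between the endpoints. Thus $R$ is $1$-Lipschitz. The image of a $1$-Lipschitz retraction of a \cat\ space is convex.

For small $\delta$, every point of $W$ is within $\delta$ of a point with $s\ge\delta$ and $F\le7$. Such points lie in sets $Y(\Delta_\omega)$ with $|\omega|$ bounded in terms of $\delta$, and there are finitely many orbits of these. So $\overline W/\pi_1\Lambda$ is totally bounded, hence compact.
\end{proof}

\subsection{The acute corners}\label{ss:corners}
We now have a local isometry $\overline W/\pi_1\Lambda\to\mathcal Y$. Its domain has two distinguished points: $z_0$, on the edge $\alpha$ at $\lambda_0$, where $y=-6$; and $z_1$, on the edge $\beta$ at $\lambda_1$, at distance $24$ from its start. Near the image of $z_i$, the space $\mathcal Y$ is a metric product $C\times(-\delta,\delta)$, in which $z_i=(o,0)$ and the second coordinate $t$ is arclength along $\alpha$ or $\beta$ towards $X$. We claim that near $z_i$,
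\begin{equation}\label{e:cone}
\overline W\subset\{(z,t):\ t\ge\sqrt3\,d(o,z)\}.
\end{equation}
At $z_1$ this holds because $F=6-\frac14t+\frac{\sqrt3}4d(o,z)$. At $z_0$ we have $F=6+f(z)-\frac{\sqrt3}4t$, where $z\in A(u)$ for a legal path $u$ starting at $\lambda_0$, and $o=(0,1)$. The directions into $A(u)$ at $o$ are $(1,-\theta)$ with $0\le\theta\le\frac12$, and $g(o)=1+10^{-4}$. So the derivative of $f$ in each unit direction is $(1-0.03\theta)/\sqrt{g^2+\theta^2}>\frac34$. By convexity $f(z)\ge\frac34d(o,z)$, which gives \eqref{e:cone}.

For $i=0,1$, attach a Euclidean right-angled triangle $\tau_i$ to $\mathcal Y$ by gluing one leg to the segment of $\alpha$ or $\beta$ that runs from $z_i$ away from $X$. We put the angle $\pi/6$ at $z_i$, so that the angle at the free vertex is $\pi/3$. Call the result $\mathcal T$. It is non-positively curved, because locally we glue along geodesics. Let $\mathcal W$ be $\overline W/\pi_1\Lambda$ with the hypotenuse of $\tau_i$ attached at $z_i$, for $i=0,1$.

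\begin{lem}\label{l:hyp}
The map $\mathcal W\to\mathcal T$ is a local isometry of compact non-positively curved spaces.
\end{lem}

\begin{proof}
It remains to check that, near $z_i$, the geodesic from a point $P$ of the hypotenuse to a point $P'=(z,t)$ of $\overline W$ passes through $z_i$. Place $P'$ at $(d(o,z),t)$ in the plane, and place $\tau_i$ in the left half-plane, with $z_i$ at the origin and the glued leg on the negative vertical axis. This preserves the distances from $P$ and $P'$ to the points of that leg. Now $P$ lies on the line of slope $\sqrt3$ through the origin, and by \eqref{e:cone} the point $P'$ lies on or above this line. So among the points of the leg, the origin minimises the sum of the distances to $P$ and $P'$.
\end{proof}

\section{Proof of Theorem \ref{t:word}}\label{s:sphere}

Suppose first that $M$ does not halt. The space $\mathcal T$ has a \emph{horizontal side}, consisting of the part over the bottom of the horizontal collar together with the free leg of $\tau_0$. It has a \emph{vertical side}, consisting of the right boundary of the vertical collar together with the free leg of $\tau_1$. The two sides meet in a single point, a flat corner of angle $\pi/2$. Each has a metric product neighbourhood, except at the free vertex of $\tau_i$, which is a flat corner of angle $\pi/3$. Since $F\ge7$ on the outer boundaries of the collars, $\mathcal W$ meets the sides only at these two free vertices.

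Double $\mathcal T$ along its horizontal side, and double the result along the union of the two vertical sides. We obtain a non-positively curved space, which we call a \emph{rhombus}. It has four flat corners of angle $2\pi/3$, alternately of types $0$ and $1$, and four local isometries from $\mathcal W$ joining consecutive corners.

Label the vertices of a cube alternately $0$ and $1$, and take a rhombus for each face, matching corners with vertices of the same type. For each edge of the cube, join the two adjacent rhombi by a tube $\mathcal W\times[0,1]$. By Lemma \ref{l:hyp} the result is non-positively curved. At each vertex of the cube, the ends of three tubes form a circuit of three unit segments; fill it with an equilateral triangle. Near this triangle the space is a flat surface, since the total angle at each of its vertices is
\[
\frac{2\pi}3+\frac\pi2+\frac\pi2+\frac\pi3=2\pi.
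\]
Finally, remove a small open square from the interior of one of the 24 copies of $\tau_0$. The resulting space $Z$ is compact and non-positively curved. The boundary of the missing square is a closed local geodesic, so it is essential.

Now let $M$ be arbitrary. We repeat this assembly with finite complexes. Replace $\mathcal T$ by $X^+\cup\tau_0\cup\tau_1$. Replace $\mathcal W$ by the graph $\Lambda$ with an arc attached at each $\lambda_i$. Map each letter $a$ to the path $h(a)v(a)$, and map the arc at $\lambda_i$ along $\alpha$ or $\beta$ to $z_i$ and then along the hypotenuse of $\tau_i$. We obtain a finite $2$-complex $Z'$, constructed algorithmically from $M$. Read off a presentation of $G=\pi_1Z'$, and a word $w$ representing the boundary of the missing square.

If $M$ does not halt, then $Z'\subset Z$. The inclusion induces isomorphisms on the fundamental groups of $\mathcal T$, of its sides and of $\mathcal W$. By van Kampen's theorem $G\cong\pi_1Z$, and $w\ne1$.

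If $M$ halts, Proposition \ref{p:speed}(1) gives a legal path $u$ from $\lambda_0$ to $\lambda_1$. The union of $\Delta_{\alpha u\beta}$ with copies of $\tau_0$ and $\tau_1$ is a disc that maps to $X^+\cup\tau_0\cup\tau_1$. Its boundary consists of an arc in the horizontal side, an arc in the vertical side, and the image of the path $u$ prolonged by the two attached arcs. Take this disc in each of the 24 copies, the product of the prolonged path with $[0,1]$ in each of the 12 tubes, and the 8 equilateral triangles. They fit together to form a $2$-sphere that passes over the missing square exactly once. Removing that square from the sphere leaves a disc in $Z'$ with boundary $w$. So $w=1$.

This proves Theorem \ref{t:word}, and with it Theorem B.\qed

\section{Proof of Theorems A, C and D}

Suppose that a recursively enumerable set of presentations represents every \cat\ group but omits a finitely presented group $Q$. Isomorphism of finitely presented groups is a recursively enumerable relation, so we can list the machines $M$ for which $H_M$ is represented. By Theorem B these are exactly the machines that do not halt, which is impossible. This proves Corollary \ref{c:re}, because the three classes named there contain the \cat\ groups and omit every group with unsolvable word problem.

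From now on take $Q=1$. Then every $H_M$ is a torsion-free \cat\ group, and
\[
M\text{ halts}\iff H_M=1\iff H_2(H_M,\Z)=0.
\]
A uniform solution to the word problem would decide triviality, and a finite $3$-skeleton of a classifying space would allow us to compute $H_2$. Theorems A and C follow.

For Theorem D we need certificates for polyhedral groups. The use of Tarski's decision procedure for the real field to test curvature is due to Elder and McCammond \cite{EM}.

\begin{lem}\label{l:tarski}
One can recursively enumerate the pairs $(K,\gamma)$ in which $K$ is a finite simplicial complex admitting a non-positively curved piecewise Euclidean metric and $\gamma$ is an essential edge loop.
\end{lem}

\begin{proof}
An $m$-string is a concatenation of at most $m$ segments, each lying in one cell. Given $K$ and $m$, consider the following condition on the edge lengths: in the tangent cone at each vertex, every $(m+1)$-string can be replaced by an $m$-string with the same endpoints that is no longer. This is a first-order condition over the real field. For a given metric it holds for large $m$, because geodesics of bounded length cross boundedly many cells \cite[I.7.28]{BH} and the cones are invariant under scaling.

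When the condition holds, distance in each cone is an infimum over $m$-strings, and so is first-order definable. The same is then true of the \cat\ inequality in the cones, and of the statement that a given closed sequence of simplices carries a non-constant locally geodesic loop based at a given vertex. By Tarski's theorem we can decide whether there are edge lengths for which all of this holds. In a non-positively curved complex, the essential based homotopy classes are exactly those containing such a loop, and the sequence of simplices determines the class. We therefore run through all $K$, all $m$ and all sequences, and list the edge loops in the classes that we find.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $\mathcal E$ be the set of machines $M$ for which $H_M$ has a non-trivial homomorphism to a group of one of the three kinds. A non-trivial finitely generated linear group has a non-trivial finite quotient, and finite groups are automatic, so we may ignore linear groups. Presentations of automatic groups can be enumerated together with solutions to their word problems \cite[Chapter 5]{E+}. Homomorphisms between finitely presented groups can also be enumerated. Together with Lemma \ref{l:tarski}, this shows that $\mathcal E$ is recursively enumerable.

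No machine in $\mathcal E$ halts. Since the set of non-halting machines is not recursively enumerable, some non-halting $M$ lies outside $\mathcal E$, and $H_M$ is the required group. Being torsion-free, it would act freely in any geometric cellular action on a piecewise Euclidean \cat\ complex, and would thus be the fundamental group of a finite non-positively curved complex.
\end{proof}

\begin{remark}
By Lemma \ref{l:tarski}, triviality is decidable among the fundamental groups of finite non-positively curved piecewise Euclidean complexes. So such complexes could not have been used to prove Theorem A. Our argument does not decide whether the isomorphism problem is solvable in this smaller class.
\end{remark}

\end{document}
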